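\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Non-invertible Lipschitz maps]{Failure of Invariance of Domain and of Hadamard's Theorem for Lipschitz Maps on the Classical Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be a Banach space containing a copy of $c_0$ or a complemented copy of $\ell_p$, $1\le p<\infty$. We construct a bi-Lipschitz map from $X$ onto the complement of its open unit ball which is the identity outside a bounded set. It follows that the unit ball is Lipschitz equivalent to the unit sphere in $c_0$, $C[0,1]$, $\ell_p$ and $L_p$, $1\le p\le\infty$. We also construct Lipschitz, continuously G\^ateaux differentiable maps on $c_0$ and $\ell_p$, $p<\infty$, whose derivatives are uniformly invertible and which are injective on no open set.
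\end{abstract}

\maketitle

\section{Introduction}

A basic problem of nonlinear analysis is to decide when a map with no infinitesimal degeneracy is invertible. For a $C^1$-map $f:X\to Y$ between Banach spaces, the Hadamard--L\'evy theorem gives the answer: $f$ is a global diffeomorphism if all its derivatives are isomorphisms and
\begin{equation}\label{HL}
\sup_{x\in X}\|f'(x)^{-1}\|<\infty
\end{equation}
(see Plastock \cite{Plastock}). For locally Lipschitz maps of $\R^n$, the local and global inversion theorems of Clarke \cite{Clarke} and Pourciau \cite{Pourciau} replace the derivative by a generalized Jacobian. In finite dimensions one only has to bound $\|f(x)-f(y)\|$ from below, because openness is then supplied by Brouwer's invariance of domain.

In infinite dimensions the known nonsmooth theorems carry further hypotheses. John \cite{John} assumes that the map is already a local homeomorphism. Jaramillo, Lajara and Madiedo \cite{JLM} obtain openness from a chain rule condition on a pseudo-Jacobian, and their extension of Pourciau's theorem requires the generalized Jacobian of P\'ales and Zeidan \cite{PZ} to be upper semicontinuous in norm. Ivanov, Jaramillo, Lajara and Zlateva \cite{IJLZ}, and recently Hamamdjiev and Zlateva \cite{HZ}, invert G\^ateaux differentiable maps under a bound on the norm oscillation of the derivative. Two questions lie behind these restrictions. Does any form of invariance of domain survive for bi-Lipschitz maps? And does \eqref{HL} imply injectivity when the derivative is not norm continuous?

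Because of the shift operator, in the first question the range should be assumed to have an interior point. We then have the Lipschitz case of Nirenberg's problem \cite{Nirenberg} on the surjectivity of expanding maps. That problem has a positive answer for differentiable maps \cite{CL}, while continuous counterexamples were found by Morel and Steinlein \cite{MS} in $\ell_1$ and by Ives and Preiss \cite{IP} in Hilbert space. The question is also tied to a well-known problem of nonlinear geometry. Klee \cite{Klee} proved that the Hilbert ball is homeomorphic to its sphere. Benyamini and Sternfeld \cite{BS}, extending work of Nowak \cite{Nowak}, found a Lipschitz retraction of the ball onto the sphere in every infinite-dimensional space. The problem is whether a ball can be Lipschitz equivalent to its sphere, or a space to one of its closed half-spaces. We refer to \cite{BL} for background, and to Nahum \cite{Nahum} and Ives \cite{Ives} for equivalent formulations. We know of no published example of a space in which this happens.

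The purpose of this paper is to answer both questions in the negative and to solve the ball--sphere problem for the classical spaces. In Section 2 we introduce {\it half-line factors} (Definition \ref{hlf}). We exhibit such a factor in $\ell_1$ and in every space containing $c_0$, by means of Pitman's transform from probability theory (Examples \ref{c0} and \ref{l1}). The spaces $\ell_p$, $1<p<\infty$, need a different construction, in which the tail of a sequence absorbs a sphere at all scales (Theorem \ref{lp}). Section 3 contains the main result, Theorem \ref{main}: {\it if $X$ contains $c_0$ or a complemented $\ell_p$, $1\le p<\infty$, then there is a bi-Lipschitz map from $X$ onto the complement of the open unit ball which moves no point of norm at least $2$.} This covers all infinite-dimensional spaces $C(K)$ and $L_p(\mu)$, $1\le p\le\infty$, and all non-reflexive Banach lattices. If $X$ is also isomorphic to its hyperplanes, then its ball is Lipschitz equivalent to its sphere and carries a fixed point free Lipschitz involution (Corollary \ref{ball}). Lastly, Theorem \ref{gateaux} shows that the Hadamard--L\'evy theorem is false for Lipschitz, continuously G\^ateaux differentiable maps. Hence the theorems of Clarke and Pourciau, as originally stated, fail in Hilbert space.

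\section{Half-line factors}

We begin with the notation. All spaces are real, and $B_X$, $\overline B_X$, $S_X$ are the open unit ball, the closed unit ball and the unit sphere of $X$. For metric spaces, $M\simeq N$ means that there is a bi-Lipschitz bijection from $M$ onto $N$. Products carry any of the usual equivalent metrics. We write $a\lesssim b$ if $a$ is at most a constant multiple of $b$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The infimum of the Lipschitz constants of $f$ on neighborhoods of $x$ is denoted by $\Lip f(x)$.

By the contraction principle, if $R-\Id$ and $\tilde R-\Id$ are $\frac12$-Lipschitz maps of a Banach space, then $R$ and $\tilde R$ are bijections with $2$-Lipschitz inverses, and
\begin{equation}\label{inv}
\|R^{-1}y-\tilde R^{-1}y\|\le 2\|Rx-\tilde Rx\|,\qquad x=R^{-1}y .
\end{equation}

Our counterexamples to invariance of domain will all come from the next property.

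\begin{defn}\label{hlf}
A Banach space $X$ has a {\it half-line factor} if $X\simeq[0,\infty)\times N$ for some metric space $N$.
\end{defn}

If a complemented subspace of $X$ has a half-line factor, then so does $X$. The first two examples use a discrete form of Pitman's transform $2M-X$ \cite{Pitman}. They rest on the following fact about real numbers: if $\xi+\eta=m+m'$, then
\begin{equation}\label{pit}
m=\max\{\xi,m'\}\quad\Longleftrightarrow\quad m'=\min\{m,\eta\}.
\end{equation}
Indeed, $m-\xi=\eta-m'$, and both sides say that the smaller of this number and $m-m'$ is zero.

\begin{ex}\label{c0}
{\it Every Banach space $X$ containing a copy of $c_0$ has a half-line factor.} Let $\iota:c_0\to X$ be an isomorphic embedding. The Hahn--Banach theorem gives a bounded operator $A:X\to\ell_\infty$ such that $A\iota$ is the inclusion. Put
$$
\xi_k(x)=(Ax)_k-\limsup_j\,(Ax)_j,\qquad k\ge0 .
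$$
Then $\xi:X\to\ell_\infty$ is Lipschitz, $\limsup_k\xi_k(x)=0$, and $\xi(x+\iota d)=\xi(x)+d$ for $d\in c_0$. Let $N=\{y\in X:\xi_k(y)\le0\text{ for all }k\}$. For $x\in X$, the sequence $m_k=\sup_{j\ge k}\xi_j(x)$ decreases to zero, and we define
$$
\Pi(x)=\bigl(m_0,\ x-\iota((m_k+m_{k+1})_k)\bigr)\in[0,\infty)\times N .
$$
Conversely, for $(t,y)\in[0,\infty)\times N$ put $\eta_k=-\xi_k(y)$, $m_0=t$ and $m_{k+1}=\min\{t,\eta_0,\dots,\eta_k\}$. This sequence also decreases to zero, and we define
$$
\Pi'(t,y)=y+\iota((m_k+m_{k+1})_k).
$$
Both maps are Lipschitz. The only null sequence satisfying $m_k=\max\{\xi_k(x),m_{k+1}\}$ for all $k$ is $m_k=\sup_{j\ge k}\xi_j(x)$. Hence \eqref{pit} shows that $\Pi$ and $\Pi'$ are mutually inverse. \hfill$\square$
\end{ex}

\begin{ex}\label{l1}
{\it The space $\ell_1$ has a half-line factor.} Identify $\ell_1$ with the space of null sequences having finite norm $\|x\|=\sum_{k\ge0}|x_k-x_{k+1}|$, and use the preceding formulas with $\iota=\xi=\Id$. We only have to check that, in both directions, $m$ depends on the data in a Lipschitz way for this norm. This is the classical variation estimate for the play operator of hysteresis theory \cite{KP}, and we include its proof.

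Given $x,\tilde x$, put $d=x-\tilde x$ and $D=m-\tilde m$. Since $m_k=\max\{x_k,m_{k+1}\}$, the number $D_k$ lies between $d_k$ and $D_{k+1}$. Thus
$$
|D_k-D_{k+1}|+|D_k-d_k|=|D_{k+1}-d_k|\le|D_{k+1}-d_{k+1}|+|d_k-d_{k+1}|,
$$
and summation gives $\|D\|\le\|d\|$. For $\Pi'$, put $d=\eta-\tilde\eta$. Now $D_{k+1}$ lies between $D_k$ and $d_k$, so
$$
|D_k-D_{k+1}|+|D_{k+1}-d_{k+1}|\le|D_k-d_k|+|d_k-d_{k+1}|,
$$
and $\|D\|\le|t-\tilde t|+2\|d\|$. \hfill$\square$
\end{ex}

We shall need two standard changes of variable in a Banach space $W$. The {\it inversion} is the involution $I(x)=x/\|x\|^2$ of $W\setminus\{0\}$. The {\it stereographic map} $P:W\to W\oplus_1\R$ is given by $Px=(x,1-\|x\|)$ for $\|x\|\le1$ and $Px=(Ix,\|Ix\|-1)$ for $\|x\|\ge1$. For $A\subset W$, let $\widehat A$ be the closure of $P(A)$. In particular, $\widehat W$ is the unit sphere of $W\oplus_1\R$.

\begin{lema}\label{stereo}
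We have
$$
\|Ix-Iy\|\asymp\frac{\|x-y\|}{\|x\|\,\|y\|},\qquad \|Px-Py\|\asymp\frac{\|x-y\|}{(1+\|x\|)(1+\|y\|)} .
$$
Consequently, if $A$ and $A'$ are subsets of Banach spaces with $A\simeq A'$, then $\widehat A\simeq\widehat{A'}$.
\end{lema}

\begin{proof}
Assume $\|x\|\le\|y\|$. The identity $Ix-Iy=(x-y)/\|y\|^2+(\|x\|^{-2}-\|y\|^{-2})x$ gives the upper estimate for $I$, with constant $3$. Applying it to $Ix$ and $Iy$ gives the lower one. The estimate for $P$ follows, except when $\|x\|\le1\le\|y\|$. In that case
$$
\|Px-Py\|=\|x-Iy\|+(1-\|x\|)+(1-\|y\|^{-1}).
$$
If $\|y\|\ge2$, both sides of the claimed estimate are comparable to $1$. If $\|y\|\le2$, use the triangle inequality together with $\|y-Iy\|\asymp1-\|y\|^{-1}\asymp\|y\|-1$ and $\|y\|-\|x\|\le\|x-y\|$. The last assertion holds because a bi-Lipschitz map $f$ satisfies $1+\|f(x)\|\asymp1+\|x\|$.
\end{proof}

For the rest of the section we fix $1<p<\infty$ and write $E=\ell_p$, with norm $|\cdot|$, balls $B$, $\overline B$ and sphere $S$. We put $X=\ell_p(E)$, so that $E\oplus X$ is isomorphic to $\ell_p$.

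\begin{thm}\label{lp}
There is a bi-Lipschitz map from $E\oplus X$ onto $[0,\infty)\times X$ which takes $\{0\}\times X$ onto $\{0\}\times X$. In particular, $\ell_p$ has a half-line factor.
\end{thm}

The map $(a,h)\mapsto(|a|,h)$ fails to be injective only because it forgets the direction $a/|a|\in S$. We shall record this direction in the tail of $h$. The first ingredient is that a ball has room for a spherical factor. Its proof is a self-similar version of the infinite repetition arguments of Mazur \cite{Mazur} and Brown \cite{Brown}.

\begin{prop}\label{absorb}
There is a bi-Lipschitz bijection $\Psi:S\times\overline B\to\overline B$ with $\Psi(S\times S)=S$.
\end{prop}

\begin{proof}
Let $M=S\times E$ and $M_\rho=S\times\rho B$. Consider the cone $C=\{(a,y)\in E\oplus_\infty E:|a|=|y|\}$ and its part $C_1=\{z\in C:\|z\|\le1\}$.

\smallskip
{\it Step 1: a chart containing $S\times\{0\}$.} By \cite{BS}, there is a Lipschitz retraction $r:\overline B\to S$. Put $e=r(0)$ and fix an integer $n$ larger than twice the Lipschitz constant of $r$. For $z\in E$ let $\bar z=z/\max\{1,|z|\}$ and $v_i=r(i\bar z/n)$. Let $L_z$ be the composition, in the order $i=1,\dots,n$, of the maps $x\mapsto x+|x|(v_i-v_{i-1})$. It is a positively homogeneous bi-Lipschitz bijection of $E$ with $L_ze=r(\bar z)$. Hence $g_z(x)=L_zx/|L_zx|$ is a bijection of $S$, and $g_z(e)=z$ for $z\in S$. By \eqref{inv}, both $g_z(x)$ and $g_z^{-1}(x)$ are Lipschitz in $(x,z)$. Therefore
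$$
\Theta(x,z)=(g_z(x),\,z-g_z(x))
$$
is a bi-Lipschitz bijection of $M$, with inverse $(x,y)\mapsto(g_{x+y}^{-1}(x),x+y)$. It takes $\{e\}\times S$ onto $S\times\{0\}$.

Let $e^*$ be a norming functional of $e$, put $W=\ker e^*\oplus_\infty E$, and define $\chi:W\to M$ by
$$
\chi(q,z)=\Theta\bigl((e+q)/|e+q|,\ e+z\bigr).
$$
This is a homeomorphism onto an open set, and it is bi-Lipschitz on bounded sets. Put $o=\chi(0)=(e,0)$ and $W_\rho=\chi(\rho B_W)$. If $\rho<\rho'$, then $W_\rho$ is at positive distance from $M\setminus W_{\rho'}$. Since $S\times\{0\}\subset\chi(2\overline B_W)$, there are $\varepsilon,\delta,R>0$ with
$$
M_{2\varepsilon}\subset W_3,\qquad W_\delta\subset M_\varepsilon,\qquad W_4\subset M_R .
$$

\smallskip
{\it Step 2: a map attracting everything to $o$.} Choose $0<\theta<1$ with $3\theta\le\delta$ and $\theta R\le2\varepsilon$. Let $\Lambda_1:M\to M$ be the identity for $|y|\le\varepsilon$, the map $(x,y)\mapsto(x,\theta y)$ for $|y|\ge2\varepsilon/\theta$, and affine on each ray of the variable $y$ in between. Similarly, let $\Lambda_2:M\to M$ be the identity off $W_4$, the map $\chi(w)\mapsto\chi(\theta w)$ on $W_3$, and affine on each ray of the chart in between. Then $\Lambda=\Lambda_2\Lambda_1$ is a bi-Lipschitz bijection of $M$ such that
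\begin{enumerate}
\item[(a)] $\Lambda(x,y)=(x,\theta y)$ for $|y|\ge R/\theta$;
\item[(b)] $\Lambda(M_R)\subset W_\delta$;
\item[(c)] $\Lambda(\chi(w))=\chi(\theta w)$ for $\|w\|<\delta$.
\end{enumerate}
Let $j(a,y)=(a/|a|,y)$ on $C\setminus\{0\}$. Define $F:C\to M$ by $F(0)=o$ and
$$
F(z)=\Lambda^k\bigl(j(\theta^{-k}z)\bigr)\qquad\text{if }k\ge0\text{ and }\|z\|\ge\theta^kR .
$$
By (a), this does not depend on $k$. The map $F$ takes $\{\|z\|\ge\theta^kR\}$ bijectively onto $M\setminus\Lambda^k(M_R)$, and it is bi-Lipschitz on every annulus $\{\rho\le\|z\|\le\rho'\}$, $\rho>0$. By (b) and (c), the sets $\Lambda^k(M_R)$ are neighborhoods of $o$ with intersection $\{o\}$. So $F$ is a bijection. Also, $F(\theta z)=\Lambda F(z)$.

On $\{\|z\|<\theta R\}$ the map $G=\chi^{-1}F$ is defined and injective, its range is a neighborhood of $0$, and $G(\theta z)=\theta G(z)$. This relation extends it to a bijection $G:C\to W$. By scaling, $G$ is bi-Lipschitz on annuli and $\|G(z)\|\asymp\|z\|$. It follows that $G$ is bi-Lipschitz. Indeed, if $\|z'\|/\|z\|$ is small enough, then both $\|z-z'\|$ and $\|G(z)-G(z')\|$ are comparable to $\|z\|$, and all other pairs with $\|z'\|\le\|z\|$ can be scaled by a power of $\theta$ into one fixed annulus. Thus
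\begin{equation}\label{CW}
C\simeq W .
\end{equation}
Moreover, $F$ is bi-Lipschitz on $\{\|z\|<\theta R\}$, where it equals $\chi G$, and on $\{\theta^2R\le\|z\|\le R\}$. It takes $\{\|z\|<\theta^2R\}$ and $\{\|z\|\ge\theta R\}$ onto $\Lambda^2(M_R)$ and $\Lambda^2(M\setminus M_{R/\theta})$, which are at positive distance. Hence $F$ is bi-Lipschitz on $\{\|z\|\le R\}$. After rescaling we obtain a bi-Lipschitz bijection
$$
F_1:C_1\to S\times\overline B
$$
which is the identity on $S\times S$.

\smallskip
{\it Step 3: doubling.} We have $\widehat C=\{(z,\pm(1-\|z\|)):z\in C_1\}$. If $F_1(z)=(x,y)$, then $1-\|z\|\asymp1-|y|$, because these are the distances of $z$ and $F_1(z)$ to $S\times S$. Therefore $(z,\pm(1-\|z\|))\mapsto(x,y,\pm(1-|y|))$ is a bi-Lipschitz bijection from $\widehat C$ onto $S\times\widehat E$. Both $E\oplus\R$ and $W\oplus\R$ are isomorphic to $E$, so \eqref{CW} and Lemma \ref{stereo} give
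$$
S\times S\simeq S\times\widehat E\simeq\widehat C\simeq\widehat W\simeq S .
$$
Extend this equivalence homogeneously to a bi-Lipschitz bijection $C_1\to\overline B$, and compose it with $F_1^{-1}$.
\end{proof}

Next we consider the open half-space $H=\{z=(t,h):t>0\}$ of $\R\oplus_1X$, and the function $\tau(z)=t^p$. From now on, homogeneous means positively homogeneous. If a map $f$ on $H$ is homogeneous of degree $q$, we put
$$
[f]=\sup_{h\in X}\Lip f(1,h),
$$
so that $\Lip f(t,h)\le[f]\,t^{q-1}$. The second ingredient is an $E$-valued quantity $s(z)$ of size at most $2\tau(z)$ which can nevertheless be pushed in every direction.

\begin{lema}\label{moves}
There are constants $\varepsilon_0>0$ and $L\ge1$, a nondecreasing function $\omega$ with $\omega(0+)=0$, a map $s:H\to E$ homogeneous of degree $p$, and maps $T_v:H\to H$, $v\in\varepsilon_0\overline B$, homogeneous of degree one and with $T_0=\Id$, such that:
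\begin{enumerate}
\item[(i)] $|s|\le2\tau$ and $[s]<\infty$.
\item[(ii)] $[T_v-\Id]+[s\circ T_v-s]+[\tau\circ T_v-\tau]\le\omega(|v|)$.
\item[(iii)] If $z=(1,h)$, then $v\mapsto T_vz$ and $v\mapsto\tau(T_vz)$ are $L$-Lipschitz, and there is $d\in[L^{-1},L]$ such that $v\mapsto s(T_vz)-dv$ is $\frac d2$-Lipschitz.
\end{enumerate}
\end{lema}

\begin{proof}
Write $h=(h_k)_{k\ge1}$ and $\sigma_k=\sum_{j\ge k}|h_j|^p$, with the convention $|h_0|=\sigma_0=\infty$. Put
$$
w_k=\min\{|h_k|^p,\ (t^p-\sigma_{k+1})_+\},\qquad k\ge0 .
$$
These numbers describe the last $t^p$ units of mass of $h$, and $\sum_{j\ge k}w_j=\min\{\sigma_k,t^p\}$. Let $\lambda=1/(8p)$. We use the following variant of the Mazur map:
$$
\mu(\alpha,x)=(\alpha+|x|^p)^{1-1/p}\,x,\qquad \alpha\ge0,\ x\in E .
$$
Let $J(x)$ be the derivative of $|x|^p/p$. It is uniformly continuous on bounded sets, $\|J(x)\|=|x|^{p-1}$ and $\langle J(x),x\rangle=|x|^p$. With $\pi=(\alpha+|x|^p)^{1/p}>0$ and $b=x/\pi$,
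\begin{equation}\label{dmu}
|\partial_\alpha\mu|\le1,\qquad \partial_x\mu=\pi^{p-1}\bigl(\Id+(p-1)\,b\otimes J(b)\bigr),
\end{equation}
where $b\otimes\phi$ denotes the operator $u\mapsto\phi(u)b$. Reading $0/|0|$ as $0$, we define
$$
s(z)=\sum_{k\ge1}w_k\frac{h_k}{|h_k|}+\sum_{k\ge1}\bigl(\mu(\lambda w_{k-1},h_k)-\mu(0,h_k)\bigr).
$$
When $w_k=|h_k|^p$, the two terms of index $k$ add up to $\mu(\lambda w_{k-1},h_k)$.

\smallskip
{\it Proof of} (i). By \eqref{dmu}, $|s|\le(1+\lambda)\tau$. Fix a point with $t=1$, and let $n\ge1$ be the least index with $\sigma_n\le2$. On a neighborhood we have $\sigma_n<3$ and $\sigma_{n-1}>t^p$. There $w_k=0$ for $k<n-1$, and $w$ depends only on $t^p$ and $(|h_k|^p)_{k\ge n}$.

Raising $t^p$ by $\varepsilon$ changes $w$ by $\varepsilon$ in the $\ell_1$-norm. Raising one $|h_j|^p$ by $\varepsilon$ raises $w_j$ by at most $\varepsilon$, raises no other $w_k$ and preserves the sum, so it changes $w$ by at most $2\varepsilon$. Hence, for $z,\tilde z$ in the neighborhood, H\"older's inequality gives $\|w-\tilde w\|_1\lesssim\|z-\tilde z\|$ with a constant depending only on $p$. Since $w_k\le|h_k|^p$,
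$$
\Bigl|w_k\frac{h_k}{|h_k|}-\tilde w_k\frac{\tilde h_k}{|\tilde h_k|}\Bigr|\le|w_k-\tilde w_k|+2w_k^{1-1/p}|h_k-\tilde h_k| .
$$
By H\"older's inequality, this bounds the Lipschitz constant of the first sum in $s$. In the second sum only indices $k\ge n$ contribute, and the bound follows from \eqref{dmu}, $\sigma_n<3$ and H\"older's inequality again.

\smallskip
{\it Definition of $T_v$.} For $b,v\in E$ let
$$
g(b,v)=v-\frac{(p-1)\,(|b+v|^p-|b|^p)}{p\,(1+(p-1)|b|^p)}\,b .
$$
The derivative of $g$ is uniformly continuous on bounded sets, $g(b,0)=0$, and
\begin{equation}\label{dg}
\partial_vg(b,0)=\bigl(\Id+(p-1)\,b\otimes J(b)\bigr)^{-1},\qquad\|\partial_vg(b,0)\|\le2 .
\end{equation}
Put
$$
\kappa_k=\min\{1,(2-4\sigma_k/t^p)_+\},\qquad \pi_k=(\lambda w_{k-1}+|h_k|^p)^{1/p},
$$
and define $T_vz=(t',h')$ by
$$
h'_k=h_k+\kappa_k\pi_k\,g(h_k/\pi_k,v),\qquad t'^p=t^p+\|h'\|^p-\|h\|^p,
$$
with $h_k'=h_k$ if $\pi_k=0$. Only coordinates with $\sigma_k<t^p/2$ are moved, so $t'^p>t^p/2$.

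\smallskip
{\it Proof of} (ii). Fix a point with $t=1$, and now let $n\ge1$ be the least index with $\sigma_n\le2/3$. On a neighborhood, $t<2$, $\sigma_n<\frac34t^p$ and $\sigma_{n-1}>\frac12t^p$. There only coordinates $k\ge n$ are moved, and $w_k=|h_k|^p$ for these $k$. Fix $e\in S$ and put
$$
y=(y_k)_{k\ge n-1}=(w_{n-1}^{1/p}e,\,h_n,\,h_{n+1},\dots)\in\ell_p(E),\qquad\kappa=(\kappa_k)_{k\ge n}\in\ell_\infty .
$$
Then $\|y\|\le t$. As $w_{n-1}^{1/p}=\min\{|h_{n-1}|,(t^p-\sigma_n)^{1/p}\}$, the map $z\mapsto(y,\kappa)$ is Lipschitz near our point, with a constant depending only on $p$. Since $\pi_k^p=\lambda|y_{k-1}|^p+|y_k|^p$ for $k\ge n$, the increment
$$
U=(0,\,h_n'-h_n,\,h'_{n+1}-h_{n+1},\dots)
$$
is a function of $(y,\kappa,v)$.

Call a function of $(y,\kappa,v)$ {\it small} if its supremum and its Lipschitz constant in $(y,\kappa)$, on the set where $\|y\|\le2$ and $0\le\kappa_k\le1$, tend to zero with $|v|$. The supremum and the Lipschitz constant of $g(\cdot,v)$ on $\overline B$ tend to zero with $|v|$. So does the Lipschitz constant of $(\pi,x)\mapsto\pi g(x/\pi,v)$ on $\{|x|\le\pi\}$. Hence $U$ is small.

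The map $T_v$ preserves $t^p-\sigma_k$ for $1\le k\le n$. Therefore it preserves $w_k$ for $k<n$, while for $k\ge n$ the new value of $w_k$ is $|h_k'|^p$. It follows that
\begin{equation}\label{diff}
s(T_vz)-s(z)=\Sigma(y+U)-\Sigma(y),\qquad\tau(T_vz)-\tau(z)=\|y+U\|^p-\|y\|^p,
\end{equation}
where $\Sigma(y)=\sum_{k\ge n}\Xi(y_{k-1},y_k)$ and $\Xi(x',x)=\mu(\lambda|x'|^p,x)$.

The map $\Xi$ is homogeneous of degree $p$, and its derivative is bounded and uniformly continuous on annuli. Thus for each $\varepsilon>0$ there is $A_\varepsilon$ such that
$$
\|\Xi'(u)-\Xi'(\tilde u)\|\le\varepsilon\|u\|^{p-1}+A_\varepsilon\|u-\tilde u\|^{p-1},\qquad u,\tilde u\in E\oplus E .
$$
By H\"older's inequality, $\Sigma$ has a uniformly continuous derivative on bounded sets. The same is true of $\|\cdot\|^p$. Since $U$ is small, both right-hand sides of \eqref{diff} are small. Finally, $t'-t=(t^p+\Delta)^{1/p}-t$, where $\Delta$ is the second of them, so its local Lipschitz constant also tends to zero with $|v|$. This proves (ii).

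\smallskip
{\it Proof of} (iii). Let $t=1$. The derivatives in $v$ of $U$, and hence of both expressions in \eqref{diff}, are bounded and equicontinuous on $\overline B$, uniformly in $z$. This gives the two Lipschitz bounds. Put $d=\sum_k\kappa_k\pi_k^p$. Then $d\le1+\lambda$. If $l\ge1$ is the least index with $\sigma_l\le1/4$, then
$$
d\ge\lambda\sum_{k\ge l}w_{k-1}=\lambda\min\{\sigma_{l-1},1\}\ge\lambda/4 .
$$
Differentiate $\Sigma(y+U)$ at $v=0$ in a direction $u$. The coordinate $y_k$, $k\ge n$, has velocity $\dot y_k=\kappa_k\pi_k\,\partial_vg(y_k/\pi_k,0)u$. By \eqref{dmu} and \eqref{dg}, its contribution through $\Xi(y_{k-1},y_k)$ is exactly $\kappa_k\pi_k^pu$. Its contribution through $\Xi(y_k,y_{k+1})$ has norm at most
$$
\lambda p\,|y_k|^{p-1}|\dot y_k|\le2p\lambda\,\kappa_k\pi_k^p|u|=\tfrac14\kappa_k\pi_k^p|u| .
$$
So the derivative of $v\mapsto s(T_vz)$ at $0$ is within $d/4$ of $d\Id$. By equicontinuity it is within $d/2$ of $d\Id$ on $\varepsilon_0\overline B$, for some $\varepsilon_0\in(0,1]$ independent of $z$.
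\end{proof}

Put $\delta=1/(4L^2)$, and define on $H$
$$
\rho=\max\{\delta\tau,|s|\},\qquad\beta=s/\rho .
$$
The map $\beta:H\to\overline B$ is homogeneous of degree zero and $[\beta]<\infty$. The third ingredient carries one fibre of $\beta$ onto another, in the manner of Ehresmann's fibration theorem. We call a pair $(c,c')$ {\it $\eta$-admissible} if $|c-c'|\le\eta$ and the two points lie either both in $B$ or both in $S$.

\begin{lema}\label{transport}
There are $\eta>0$ and homogeneous bijections $R_{c,c'}:H\to H$ of degree one, defined for $\eta$-admissible pairs, such that for all $z=(t,h)\in H$:
\begin{enumerate}
\item[(i)] $R_{c,c'}-\Id$ is $\frac12$-Lipschitz and $\|R_{c,c'}z-z\|\le t/2$.
\item[(ii)] $\|R_{c,c'}z-R_{\tilde c,\tilde c'}z\|\lesssim t\,(|c-\tilde c|+|c'-\tilde c'|)$.
\item[(iii)] $\beta(z)=c$ if and only if $\beta(R_{c,c'}z)=c'$.
\end{enumerate}
\end{lema}

\begin{proof}
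Let $\eta\le\min\{1/2,\varepsilon_0/(8L)\}$ and consider the equation in $v$
\begin{equation}\label{eq}
s(T_vz)-s(z)-\delta\bigl(\tau(T_vz)-\tau(z)\bigr)c'=\rho(z)(c'-c).
\end{equation}
For $t=1$ we have $\rho\le2$. The left-hand side vanishes at $v=0$, and it differs from $dv$ by a map with Lipschitz constant at most $d/2+\delta L\le3d/4$. By the contraction principle there is a unique solution $v=v(z)\in\varepsilon_0\overline B$, and $|v(z)|\le8L\eta$. It is homogeneous of degree zero in $z$.

As a function of $v$, the left-hand side multiplies distances by at least $1/(4L)$. Hence $v(z)$ is Lipschitz in $(c,c')$, uniformly in $z$, and Lemma \ref{moves} yields $[v]\lesssim\omega(8L\eta)+\eta$. Put $R_{c,c'}z=T_{v(z)}z$. Then (ii) holds. Since
$$
[R_{c,c'}-\Id]\le\omega(8L\eta)+L[v]\qquad\text{and}\qquad\|R_{c,c'}z-z\|\le8L^2\eta\,t,
$$
so does (i), if $\eta$ is small. Extended by the identity off $H$, the map $R_{c,c'}$ is a $\frac12$-Lipschitz perturbation of the identity of $\R\oplus_1X$. So it is a bijection of this space, and hence of $H$.

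For (iii), use primes for values at $R_{c,c'}z$, and put $\zeta=\rho-\delta\tau\ge0$. Note that $\zeta>0$ implies $|\beta|=1$. Equation \eqref{eq} reads
$$
s'-(\delta\tau'+\zeta)c'=s-\rho c .
$$
Suppose that $\beta=c$. Then $s'=(\delta\tau'+\zeta)c'$, and either $|c'|=1$ or $\zeta=0$. In both cases $\rho'=\delta\tau'+\zeta$, so $\beta'=c'$.

Suppose now that $\beta'=c'$. Then $s=\rho c+\gamma c'$ with $\gamma=\zeta'-\zeta>-\rho$. If $\gamma>0$, then $\zeta'>0$, so $|c|=|c'|=1$ and $|s|\ge\rho+\gamma-\gamma\eta>\rho$, which is impossible. If $\gamma<0$, then $\zeta>0$, so $|s|=\rho$; but $|s|\le\rho+\gamma+|\gamma|\eta<\rho$. Thus $\gamma=0$ and $\beta=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lp}]
We first construct a Lipschitz homotopy $\Gamma_\theta:S\times\overline B\to\overline B$, $0\le\theta\le1$, such that $\Gamma_0(u,c)=c$, $\Gamma_1=\Psi$, and $\Gamma_\theta(u,c)\in S$ exactly when $c\in S$. Let $r$ and $e=r(0)$ be as in Proposition \ref{absorb}. Join $c$ to $|c|r(c)$ by a segment, and continue to $|c|e$ along $\theta\mapsto|c|r((1-\theta)c)$. Join $\Psi(u,c)$ to $|\Psi(u,c)|e$ in the same way, and connect the two endpoints by a segment. The concatenated path has the required properties, because $\Psi(S\times S)=S$.

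For a large fixed $n$, consecutive points $c_i=\Gamma_{i/n}(u,c)$ form $\eta$-admissible pairs. Put
$$
Q_{u,c}=R_{c_{n-1},c_n}\circ\dots\circ R_{c_0,c_1}.
$$
By Lemma \ref{transport} and \eqref{inv}, these are uniformly bi-Lipschitz bijections of $H$ which change $t$ by a factor of at most $2^n$. Both $Q_{u,c}(t,h)$ and $Q_{u,c}^{-1}(t,h)$ are Lipschitz in $(u,c)$ with constant $\lesssim t$. Moreover, $Q_{u,c}$ takes $\beta^{-1}(c)$ onto $\beta^{-1}(\Psi(u,c))$.

Define $\Phi:(E\setminus\{0\})\times X\to H$ by
$$
\Phi(a,h)=Q_{u,\beta(z)}(z),\qquad u=a/|a|,\quad z=(|a|,h).
$$
Since $\beta(\Phi(a,h))=\Psi(u,\beta(z))$, this map is a bijection. Its inverse is given by
$$
(u,c)=\Psi^{-1}(\beta(z')),\qquad(t,h)=Q_{u,c}^{-1}(z'),\qquad\Phi^{-1}(z')=(tu,h).
$$
In both formulas the parameters $u$ and $c=\beta(z)$ have local Lipschitz constants $\lesssim1/t$, and they enter with a Lipschitz constant $\lesssim t$. So the local Lipschitz constants of $\Phi$ and $\Phi^{-1}$ are bounded. The set $H$ is convex, and any two points of $(E\setminus\{0\})\times X$ are joined in this set by polygons of length arbitrarily close to their distance. Therefore $\Phi$ is bi-Lipschitz. Its extension to the closures is the required map.
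\end{proof}

\section{Non-invertible Lipschitz maps}

We now return to the two questions of the Introduction. We start with invariance of domain.

\begin{thm}\label{main}
Let $X$ be a Banach space which contains a copy of $c_0$, or a complemented copy of $\ell_p$ for some $1\le p<\infty$. Then:
\begin{enumerate}
\item[(i)] There is a bi-Lipschitz map from $X$ onto a closed half-space of $X$ which is the identity on a nonempty open set.
\item[(ii)] There is a bi-Lipschitz map $f$ from $X$ onto $X\setminus B_X$ such that $f(x)=x$ whenever $\|x\|\ge2$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $X=\R\oplus Y$, where the hyperplane $Y$ satisfies the same hypothesis. By Examples \ref{c0} and \ref{l1} and Theorem \ref{lp}, there is a bi-Lipschitz bijection $\Pi:Y\to[0,\infty)\times N$. Define
$$
q(s,t)=\begin{cases}(s,t)&\text{if }s\ge t,\\ (t,2t-s)&\text{if }s\le t.\end{cases}
$$
This is a bi-Lipschitz map from $\R\times[0,\infty)$ onto $[0,\infty)^2$. Hence
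$$
F=(\Id\times\Pi)^{-1}\circ(q\times\Id_N)\circ(\Id\times\Pi)
$$
is a bi-Lipschitz map from $X$ onto $[0,\infty)\times Y$. It fixes every point $(s,y)$ for which $s$ exceeds the first coordinate of $\Pi(y)$. This proves (i).

After conjugating by a translation, we may assume that $F$ is the identity near $0$ and that $F(X)=\{x^*\le1\}$ for some nonzero $x^*\in X^*$. Let $G=I\circ F\circ I$, with $G(0)=0$. Since $\|F(x)\|\asymp\|x\|$, Lemma \ref{stereo} shows that $G$ is bi-Lipschitz. It is the identity outside a bounded set, and its range is the complement of
$$
D=\{x\in X:\|x\|^2<x^*(x)\}.
$$
This set is nonempty, open, bounded and convex. Conjugating by another translation and a dilation, we may assume that $0\in D\subset B_X$ and that $G$ is the identity off $2B_X$. The Minkowski functional $\nu$ of $D$ is Lipschitz, and $\nu\ge1$ on $S_X$. For $u\in S_X$, map the segment $[0,u/\nu(u)]$ affinely onto $[0,u]$, map $[u/\nu(u),2u]$ affinely onto $[u,2u]$, and fix the rest of the ray. This defines a bi-Lipschitz bijection $R$ of $X$ with $R(D)=B_X$. Take $f=R\circ G$.
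\end{proof}

Every infinite-dimensional $C(K)$ space contains $c_0$, and every infinite-dimensional $L_p(\mu)$, $p<\infty$, contains a complemented $\ell_p$. Every non-reflexive Banach lattice contains $c_0$ or a complemented $\ell_1$ (see \cite[Chapter 2]{MN}). So the theorem applies to all these spaces.

\begin{rem}
A large multiple of $f$ is a Lipschitz expanding map whose range has interior points and is not the whole space. Thus Nirenberg's problem has a negative answer for Lipschitz maps in every space covered by the theorem.

The map $F$ in (i) shows that the hypothesis of local invertibility in John's theorem \cite{John} admits no nowhere dense exceptional set. Indeed, $F$ satisfies $\|F(x)-F(y)\|\ge c\|x-y\|$ for some $c>0$ and is a local homeomorphism off a closed nowhere dense set, yet it is not onto. In $\ell_p$, $1<p<\infty$, Theorem \ref{lp} gives such a map whose exceptional set is a subspace of infinite codimension. \hfill$\square$
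\end{rem}

We next deduce the solution of the ball--sphere problem. The last assertion below concerns a question from metric fixed point theory (see \cite{GK}). By a theorem of Goebel and Z{\l}otkiewicz \cite{GZ}, an involution of a closed convex set has a fixed point if its Lipschitz constant is less than $2$. The question is whether any bound on the constant is needed.

\begin{cor}\label{ball}
Let $X$ be as in Theorem \ref{main}. Then:
\begin{enumerate}
\item[(i)] $\overline B_X\simeq S_{X\oplus\R}$. If $X$ is isomorphic to its hyperplanes, then $\overline B_X\simeq S_X$.
\item[(ii)] Any point of $\overline B_X$ can be carried to any other by a bi-Lipschitz bijection of $\overline B_X$.
\item[(iii)] There is a Lipschitz map $T:\overline B_X\to\overline B_X$ with $T\circ T=\Id$ and $\inf_x\|Tx-x\|>0$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{main} and Lemma \ref{stereo},
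$$
S_{X\oplus_1\R}=\widehat X\simeq\widehat{X\setminus B_X}=\{(x,\|x\|-1):\|x\|\le1\}\simeq\overline B_X .
$$
Isomorphic spaces have Lipschitz equivalent spheres, so (i) follows. It now suffices to prove (ii) and (iii) for a sphere. If $v,v'$ are unit vectors with $\|v-v'\|\le1/2$, then the map $x\mapsto x+\|x\|(v'-v)$, followed by normalization, is a bi-Lipschitz bijection of the sphere taking $v$ to $v'$. Compositions of such maps give (ii). The antipodal map gives (iii).
\end{proof}

We turn to injectivity. Following \cite{HZ}, a continuous and G\^ateaux differentiable map $f$ is called {\it continuously G\^ateaux differentiable} if $(x,v)\mapsto f'(x)v$ is continuous.

\begin{thm}\label{gateaux}
Let $X$ contain a complemented copy of $c_0$ or of $\ell_p$, $1\le p<\infty$. There is a Lipschitz, continuously G\^ateaux differentiable map $f:X\to X$ such that:
\begin{enumerate}
\item[(i)] Every $f'(x)$ is an isomorphism onto $X$, and $\sup_x\|f'(x)^{-1}\|<\infty$.
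\item[(ii)] Every fibre $f^{-1}(y)$ is homeomorphic to $\R$. In particular, $f$ is injective on no nonempty open set.
\end{enumerate}
\end{thm}

The proof depends on a version of the twisting construction of Nash \cite{Nash}.

\begin{lema}\label{twist}
Let $1\le p\le\infty$ and $\varepsilon>0$. Let $G$ be a finite-dimensional normed space and $\phi:G\to G^*$ a bounded, uniformly continuous map. Then there are an integer $m$, a $C^1$-map $w:G\to\ell_p^{m}$ and a uniformly continuous map $u:G\to\ell_p^m$ such that, for all $x\in G$,
$$
\|w(x)\|\le\varepsilon,\qquad\tfrac12\le\|u(x)\|\le2,\qquad\|w'(x)-u(x)\otimes\phi(x)\|\le\varepsilon .
$$
\end{lema}

\begin{proof}
By convolution, choose a smooth Lipschitz map $\tilde\phi$ uniformly within $\varepsilon/8$ of $\phi$. Its range has compact closure $K$. Choose $\phi_1,\dots,\phi_n\in G^*$ and nonnegative $C^1$-functions $\chi_i$ on a neighborhood of $K$, such that $\chi_i$ vanishes at distance more than $\varepsilon/8$ from $\phi_i$ and $\|(\chi_i)_{i}\|_p=1$ on $K$. With $m=2n$ and $N>0$, put
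\begin{align*}
w(x)&=N^{-1}\Bigl(\chi_i(\tilde\phi(x))\bigl(\sin N\phi_i(x),\,-\cos N\phi_i(x)\bigr)\Bigr)_{i\le n},\\
u(x)&=\Bigl(\chi_i(\tilde\phi(x))\bigl(\cos N\phi_i(x),\,\sin N\phi_i(x)\bigr)\Bigr)_{i\le n}.
\end{align*}
Then $u$ is Lipschitz, $\frac12\le\|u\|\le2$ and $\|w\|\le2/N$. Whenever $\chi_i(\tilde\phi(x))\ne0$, we have $\|\phi_i-\phi(x)\|\le\varepsilon/4$. Hence $\|w'-u\otimes\phi\|\le\varepsilon/2+O(1/N)$, and a large $N$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gateaux}]
Using the identity on a complement, we may assume that $X=\ell_p$ or $X=c_0$. In the latter case put $p=\infty$. Let $\varepsilon_j=2^{-j}/84$. We construct inductively spaces $F_j=\ell_p^{m_j}$, with partial $\ell_p$-sums $G_j=F_0\oplus\dots\oplus F_j$, and uniformly continuous maps $\phi_j:G_j\to F_j^*\subset G_j^*$ with $\|\phi_j\|\le4$.

Start with $F_0=\R$, and let $\phi_0$ be constantly equal to the identity functional. Given $\phi_{j-1}$, Lemma \ref{twist} with $\varepsilon=\varepsilon_j$ provides $F_j$ and maps $w_j,u_j:G_{j-1}\to F_j$. A partition of unity on the compact set $\{u\in F_j:\frac12\le\|u\|\le2\}$ gives a continuous map $\psi$ from it into $F_j^*$ with $\|\psi(u)\|\le4$ and $\langle\psi(u),u\rangle=1$. Put $\phi_j=\psi\circ u_j$, regarded as a function on $G_j$.

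Let $X_0$ and $X_1$ be the $\ell_p$-sums (the $c_0$-sums if $p=\infty$) of $(F_j)_{j\ge0}$ and $(F_j)_{j\ge1}$. Both are isometric to $X$. Define $f:X_0\to X_1$ by
$$
f(x)=\bigl(x_j-2w_j(x_0,\dots,x_{j-1})\bigr)_{j\ge1}.
$$
Given $x_0$ and $y$, the equation $f(x)=y$ determines $x_1,x_2,\dots$ successively. Since $\sum_j\sup\|w_j\|<\infty$, the solution belongs to $X_0$ and is continuous in $(x_0,y)$. So $x\mapsto(x_0,f(x))$ is a homeomorphism onto $\R\times X_1$, which proves (ii).

Let $D(x)$ be the operator obtained by differentiating $f$ coordinatewise, and put
$$
A(x)v=\bigl(v_j-2\langle\phi_{j-1},v_{j-1}\rangle\,u_j\bigr)_{j\ge1},
$$
where $\phi_{j-1}$ and $u_j$ are evaluated at $x$. Then $\|A(x)\|\le17$ and $\|D(x)-A(x)\|\le2\sum_j\varepsilon_j=1/42$. For fixed $v$, each coordinate of $D(x)v$ is continuous in $x$, and
$$
\|((D(x)v)_j)_{j>n}\|\le17\,\|(v_j)_{j\ge n}\|+2^{-n}\|v\|,
$$
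which tends to zero uniformly in $x$. Hence $(x,v)\mapsto D(x)v$ is continuous. The identity $f(x+v)-f(x)=\int_0^1D(x+tv)v\,dt$ holds in each coordinate. So $f$ is Lipschitz and continuously G\^ateaux differentiable, with $f'=D$.

It remains to invert $A(x)$. Suppose that $A(x)v=y$, and put $\alpha_j=\langle\phi_j,v_j\rangle$. Since $\langle\phi_j,u_j\rangle=1$, we have $\alpha_j-2\alpha_{j-1}=\langle\phi_j,y_j\rangle$ for $j\ge1$. The only bounded solution of this recurrence is
$$
\alpha_j=-\sum_{i\ge1}2^{-i}\langle\phi_{j+i},y_{j+i}\rangle,
$$
and it satisfies $\|\alpha\|_p\le4\|y\|$. Then $v_0=\alpha_0$ and $v_j=y_j+2\alpha_{j-1}u_j$. Conversely, for every $y\in X_1$ these formulas define a solution $v\in X_0$, with $\|v\|\le21\|y\|$. Thus $A(x)$ is an isomorphism with $\|A(x)^{-1}\|\le21$. Consequently $f'(x)$ is an isomorphism and $\|f'(x)^{-1}\|\le42$.
\end{proof}

\begin{rem}
Take $X=\ell_2$. The restriction of $f'(x)$ to any finite-dimensional subspace is norm continuous in $x$, so the P\'ales--Zeidan generalized Jacobian of $f$ at each point is the singleton $\{f'(x)\}$. Therefore upper semicontinuity cannot be omitted from the infinite-dimensional Pourciau theorem \cite[Corollary 3.10]{JLM}. Likewise, the condition
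$$
\limsup_{z\to x}\|f'(z)-f'(x)\|<\|f'(x)^{-1}\|^{-1}
$$
cannot be omitted from the main theorem of \cite{HZ}. \hfill$\square$
\end{rem}

We close with what remains open. We do not know whether Theorem \ref{main} holds in every infinite-dimensional Banach space. Our methods do not cover, for example, Tsirelson's space or the hereditarily indecomposable spaces.

\end{document}
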